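\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmi}{{\rm i}}
\newcommand{\Jou}{\mathcal{J}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{The billiard inside any curve shrinking by the curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curvature flow shrinks every closed embedded plane curve to a round point, and the billiard inside a circle is integrable. We prove that, unless the initial curve is a circle, the billiard is nevertheless chaotic at every time close enough to the extinction time. Infinitely many resonant caustics are broken, infinitely many separatrices split, and the topological entropy is positive in every neighborhood of the boundary. No symmetry, genericity or smallness is required of the initial curve.
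\end{abstract}

\maketitle

\section{Introduction}

The \emph{curvature flow} moves each point of a plane curve along the normal, with velocity equal to the curvature. By the theorems of Gage and Hamilton~\cite{GH} and Grayson~\cite{Gr}, a smooth closed embedded curve $Q_0$ evolves into curves $Q_t$, $0\le t<T$, which eventually have positive curvature and collapse to a point at the \emph{extinction time} $T$. After rescaling, they converge smoothly to a circle.

Each convex curve defines a billiard map~\cite{Bi}, and the circle defines the simplest one. It is natural to ask whether the flow simplifies the billiard dynamics. Damasceno, Dias Carneiro and Ram\'{\i}rez-Ros~\cite{DDR}, following an example of Jane~\cite{Ja} for the Ricci flow, showed that it need not do so at first. An ellipse, which has zero topological entropy, acquires positive entropy under a short deformation by the flow. Their Melnikov computation concerns ellipses and small times. It does not say what happens to other curves, or once the flow has had time to round the table.

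We prove that the flow always ends in chaotic tables.

\begin{theorem}\label{thm:Main}
Let $Q_0$ be a smooth closed embedded plane curve that is not a circle. There is $t_0<T$ such that, for every $t\in(t_0,T)$, the billiard inside $Q_t$ has the following properties.
\begin{enumerate}
\item For all $q$ in an infinite set of integers with bounded gaps, there is no resonant caustic of rotation number $1/q$. There is instead a hyperbolic periodic orbit whose separatrices split.
\item Every neighborhood of the boundary of the phase space contains a compact invariant set with positive topological entropy, and transverse homoclinic orbits.
\item There is no nonconstant real analytic first integral.
\end{enumerate}
\end{theorem}

Two recent results are close to this one, but do not imply it. Baldom\'a, Florio, Leguil and Seara~\cite{BFLS} proved that positive entropy is an open and dense property of analytic convex tables. This says nothing about a given table or a given orbit of the flow. A proof of the Birkhoff conjecture near the boundary has appeared in the preprint~\cite{OA}: a table with a collar foliated by caustics is an ellipse. Positive entropy has been expected for all other tables~\cite{Gu}, but it does not follow, since a resonant caustic could be replaced by a chain of islands with coinciding separatrices. We do not use either result. Nor do we decide whether zero entropy characterizes ellipses, or what happens at intermediate times.

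The proof has two steps. Both take place in the complex domain of the Lazutkin parameter of the curve. We call a table \emph{inflectional} if the singularities closest to the real axis are ordinary inflection points of the complexified curve; see Definition~\ref{def:Inflectional}.

First, we prove that $Q_t$ is inflectional for all $t$ close to $T$. The real curve becomes round, but far from the real axis its curvature converges to a nontrivial traveling wave. This wave depends only on an integer $n\ge2$, and a positivity argument locates its first singularities.

Second, we prove the following criterion. Here a $(1,q)$-periodic orbit is one that makes one turn in $q$ bounces, and the \emph{upper} invariant branches of a hyperbolic one are those whose points advance under the $q$-th iterate.

\begin{theorem}\label{thm:Criterion}
Let $Q$ be an inflectional table with $m$ singular points. Among any $m$ consecutive large integers there is a $q$ such that $Q$ has exactly two $(1,q)$-periodic orbits, one elliptic and one hyperbolic, and the upper unstable and stable branches of the latter do not coincide. Moreover, $Q$ has properties \textup{(2)} and \textup{(3)} of Theorem~\ref{thm:Main}.
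\end{theorem}

The characteristic exponents of these orbits are exponentially small in $q$, and we do not try to measure the splitting. We show that a connection would survive in a limit which is an automorphism of $\Cset^2$, where it would contradict Liouville's theorem. This last idea is due to Ushiki~\cite{Us}. Studying separatrices near the poles of the pendulum solution is the method of Lazutkin~\cite{La2} and Gelfreich~\cite{Ge} for the standard map. The influence of complex zeros of the curvature on $(1,q)$-periodic orbits was observed numerically by Mart\'{\i}n, Ram\'{\i}rez-Ros and Tamarit-Sariol~\cite{MRT2}. One \'Ecalle--Voronin invariant~\cite{Vo} has to be nonzero, and we prove this with the maximum principle. No numerical computation is needed.

Section~\ref{sec:Billiard} recalls the form of the billiard map near the boundary. Section~\ref{sec:Flow} contains the first step. We follow billiard orbits past a complex inflection point in Section~\ref{sec:Passage}, and around the whole table in Section~\ref{sec:Return}. The theorems are proved in Section~\ref{sec:Splitting}.

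\section{The billiard near the boundary}\label{sec:Billiard}

Let $Q$ be an analytic closed convex curve with curvature $\kappa>0$, arc length $s$ and tangent angle $\psi$. The \emph{Lazutkin parameter} $x$ is the multiple of $\int\kappa^{2/3}\rmd s=\int\kappa^{-1/3}\rmd\psi$ that has period one.

\begin{definition}\label{def:Inflectional}
The table $Q$ is \emph{inflectional}, with $m\ge1$ singular points, if there are $\sigma>0$ and points $x_j^*=x_j+\rmi\sigma$, $1\le j\le m$, distinct modulo $1$, such that:
\begin{enumerate}
\item $\log\kappa$ extends holomorphically to the strip $|\Im x|<\sigma$, and across all points of the line $\Im x=\sigma$ other than the $x_j^*+\Zset$;
\item as $x\to x_j^*$ in the strip, $s(x)$ has a finite limit $s_j$, and $\kappa$ is a holomorphic function of $s$ with a simple zero at $s_j$.
\end{enumerate}
\end{definition}

Near such a point, $x-x_j^*$ is $(s-s_j)^{5/3}$ times a nonvanishing holomorphic function of $s$. Hence $s$ is a holomorphic function of $(x-x_j^*)^{3/5}$. It follows that $\log\kappa$, $s$ and $\psi$ are holomorphic in a domain $\mathcal D$, which is a slightly wider strip minus the vertical slits going outward from the points $x_j\pm\rmi\sigma+\Zset$.

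Let $\chi(s,s')$ be the direction of the chord between two nearby points. It is a symmetric holomorphic function, determined by
\[
\rme^{2\rmi\chi(s,s')}=\int_s^{s'}\rme^{\rmi\psi}\Big/\int_s^{s'}\rme^{-\rmi\psi},\qquad \chi(s,s)=\psi(s).
\]
Three consecutive impacts satisfy
\begin{equation}\label{eq:Reflection}
\chi(s,s_+)+\chi(s_+,s_{++})=2\psi(s_+).
\end{equation}
Where $\kappa\ne0$, this determines $s_{++}$ holomorphically for short chords. Put $y=x_+-x$. Lazutkin~\cite{La1} showed that the billiard map has the form
\begin{equation}\label{eq:Lazutkin}
f(x,y)=\big(x+y,\;y+O(y^4)\big).
\end{equation}
It preserves an area form $y(1+O(y))\,\rmd x\wedge\rmd y$. By analytic continuation, both facts hold for small complex $y$, uniformly for $x$ in compact subsets of $\mathcal D/\Zset$.

\begin{lemma}[\cite{La1,MRT1}]\label{lem:NormalForm}
There are real analytic coordinates $X=x+O(y^2)$, $Y=y+O(y^3)$ near the boundary in which
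\[
f(X,Y)=(X+Y,Y)+O(Y^{20}).
\]
The coordinates and the estimate extend to every compact subset of $\mathcal D/\Zset$, for small complex $Y$.
\end{lemma}

\begin{proof}
Set $x(X,Y)=X+\sum_{k=2}^{20}a_k(X)Y^k$ and $y=x(X+Y,Y)-x(X,Y)$. Matching powers of $Y$ in~\eqref{eq:Lazutkin} expresses $a_k''$ as a differential polynomial in the previous coefficients and the Taylor coefficients of $f$. This expression has zero mean by area preservation. So each $a_k$ is periodic and holomorphic in $\mathcal D$.
\end{proof}

\section{A curve near its extinction time}\label{sec:Flow}

The goal of this section is the following result.

\begin{pro}\label{pro:Flow}
If $Q_0$ is not a circle, there is $n\ge2$ such that $Q_t$ is inflectional, with at most $n$ singular points, for all $t$ close enough to $T$.
\end{pro}

Let $(t_*,T)$ be the largest open interval on which the curvature is positive. Dilate $Q_t$ by the factor $(2(T-t))^{-1/2}$ and put $\tau=-\frac12\log(T-t)$. The rescaled curvature $\kappa(\psi,\tau)$ satisfies
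\begin{equation}\label{eq:Flow}
\kappa_\tau=\kappa^2(\kappa_{\psi\psi}+\kappa)-\kappa,
\end{equation}
and $\kappa\to1$ in $C^\infty$ as $\tau\to\infty$~\cite{GH}. Write $\kappa=1+v=1+\sum v_k(\tau)\rme^{\rmi k\psi}$. Then
\[
v_k'=-\mu_kv_k+N_k,\qquad \mu_k=k^2-2,\qquad N=(2v+v^2)v_{\psi\psi}+3v^2+v^3.
\]
The function $v$ is not identically zero. Otherwise $Q_{t_*}$ would be a circle, which forces $t_*=0$.

\begin{lemma}\label{lem:Decay}
There is $n\ge2$ with the following properties. Put $c=\mu_n/n$ and place the origin of $\tau$ late enough. The functions $v_k$ extend holomorphically to the sector $S=\{|\Im\tau|<\Re\tau\}$, the norm
\begin{equation}\label{eq:Norm}
\sum_k(1+k^2)\sup_{\tau\in S}\rme^{c\max(|k|,n)\Re\tau}|v_k(\tau)|
\end{equation}
is as small as we wish, and $a=\lim_{\tau\to+\infty}\rme^{\mu_n\tau}v_{-n}(\tau)$ exists and is not zero.
\end{lemma}

\begin{proof}
For $n\ge2$, consider the integral equations
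\[
v_k(\tau)=
\begin{cases}
\rme^{-\mu_k\tau}v_k(0)+\int_0^\tau\rme^{-\mu_k(\tau-r)}N_k(r)\,\rmd r,&|k|\ge n,\\[3pt]
-\int_\tau^{\tau+\infty}\rme^{-\mu_k(\tau-r)}N_k(r)\,\rmd r,&|k|<n,
\end{cases}
\]
with straight paths of integration. If the norm~\eqref{eq:Norm} is small, the sum of the suprema of $\rme^{c\max(|k|,2n)\Re\tau}|N_k|$ is bounded by a constant times its square. For $|k|>n$ the integral gains the factor $(\mu_k-c|k|)^{-1}=O(k^{-2})$. For $|k|\le n$ it is controlled because $2cn>\mu_k$. Hence, for small data, the equations define a contraction of a small ball for~\eqref{eq:Norm}. The same holds for the weaker norm
\[
\|v\|_\mu=\sum_k(1+k^2)\sup_{\tau\ge0}\rme^{\mu\tau}|v_k(\tau)|,\qquad \mu\ge0,\quad \mu_{n-1}<\mu<\mu_n.
\]

Suppose that our solution has $\|v\|_\mu<\infty$ for such a $\mu$. This is true for $n=2$ and $\mu=0$. With a late time origin this norm is small, and $v$ satisfies the integral equations. By uniqueness, $v$ is the fixed point with small norm~\eqref{eq:Norm}. The limit $a$ then exists. If $a=0$, then $v_{\pm n}$ and all lower modes are $O(\rme^{-2cn\tau})$. So $\|v\|_\mu<\infty$ for $\mu$ slightly larger than $\mu_n$, and we can pass to $n+1$.

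If this process never stops, $v$ decays faster than any exponential. We exclude this by the Dirichlet quotient argument~\cite{AN}. Let $A=-\partial_\psi\kappa^2\partial_\psi$ and $e(\tau)=\|v\|_{C^2}$, which is integrable at infinity by the case $n=2$. We have $v_\tau+Av-2v=R$, with $|R|\le Ce(|v|+|v_\psi|)$. While $v\neq0$, the quotient $\Lambda=\langle Av,v\rangle/\|v\|_{L^2}^2$ satisfies
\[
\|v\|_{L^2}^2\Lambda'=\langle A_\tau v,v\rangle-2\|(A-\Lambda)v\|_{L^2}^2+2\langle(A-\Lambda)v,R\rangle
\le Ce(1+\Lambda)\|v\|_{L^2}^2.
\]
Starting from a time at which $v\ne0$, we find that $\Lambda$ stays bounded. So the derivative of $\log\|v\|_{L^2}$ is bounded from below, and $v$ decays at most exponentially.
\end{proof}

Consider the functions
\begin{equation}\label{eq:Comoving}
(z,r)\longmapsto\kappa\big(z+\rmi c(\tau+r),\,\tau+r\big),\qquad \Im z<0,
\end{equation}
as the real parameter $\tau$ tends to infinity. They form a normal family, and the range of $r$ exhausts $\Cset$. By Lemma~\ref{lem:Decay}, any limit has the form $1+\sum_{k\ge n}c_k(r)\rme^{-\rmi kz}$, with $c_k$ bounded and entire. So the $c_k$ are constants, and $c_n=a$. Equation~\eqref{eq:Flow} determines the other coefficients recursively, because $\mu_k\ne ck$ for $k>n$.

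Therefore the functions~\eqref{eq:Comoving} converge locally uniformly to a traveling wave
\[
K=1-u(\zeta),\qquad \zeta=-a\rme^{-\rmi nz},\qquad u=\zeta+O(\zeta^2).
\]
With $D=\zeta\partial_\zeta$ and $\epsilon=2/n^2$, the germ $u$ is the unique solution of this form of
\begin{equation}\label{eq:Wave}
(1-u)^2D^2u=(1-\epsilon)Du+\epsilon u(1-u)(1-u/2).
\end{equation}

\begin{lemma}\label{lem:Positivity}
We have $Du=ug(u)/(1-u)$, where $g$ has an absolutely convergent real Taylor series on the closed unit disc, $g(0)=1$ and $g(1)=1-\epsilon$. All Taylor coefficients of $g(u)(1-u)^{-2/3}$ are positive.
\end{lemma}

\begin{proof}
Suppose that $g$ and $b=1+\sum_{j\ge1}b_ju^j$ satisfy
\begin{equation}\label{eq:gb}
g=1-\epsilon u+\epsilon(1-u)\sum_{j\ge1}\frac{b_ju^j}{j+1},\qquad b=\frac{1-u/2}{g}.
\end{equation}
The derivative of $ug/(1-u)$ is then $(1-\epsilon)(1-u)^{-2}+\epsilon b$. So the solution of $Du=ug(u)/(1-u)$ solves~\eqref{eq:Wave}, and it suffices to solve~\eqref{eq:gb}.

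For $n=2$, take $b=1$ and $g=1-u/2$. For $n\ge3$ we have $\epsilon\le2/9$. Let $\|\cdot\|$ be the sum of the moduli of the Taylor coefficients. If $\|b-1\|\le1$ and $g$ is defined by the first equation, then $\|g-(1-\epsilon u)\|\le\epsilon$. Thus
\[
\Big\|\frac{1-u/2}{g}-1\Big\|\le\frac{(1/2-\epsilon)+\epsilon}{1-2\epsilon}<1.
\]
The Schauder--Tychonoff theorem, for coefficientwise convergence, gives a real solution with $\|b-1\|\le1$.

Write $(1-u)^{-2/3}=\sum p_ju^j$. The ratios $p_{j+1}/p_j=(j+2/3)/(j+1)$ increase, so $p_{j-i}\le p_j/p_i$. The positivity thus follows once we show that $\sum_{j\ge1}|g_j|/p_j<1$. For $n=2$ this sum is $3/4$. For $n\ge3$, note that $(1/p_j+1/p_{j+1})/(j+1)$ decreases from the value $33/20$ at $j=1$. So the sum is at most $\epsilon(3/2+33/20)\le7/10$.
\end{proof}

Let $\hat x$ be the primitive of $K^{-1/3}\rmd z$ that is asymptotic to $z$ as $\Im z\to-\infty$, and put $\xi=-a\rme^{-\rmi n\hat x}$. Then $u=\xi+O(\xi^2)$ and
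\[
\xi\,\rmd u/\rmd\xi=u\,g(u)(1-u)^{-2/3}.
\]
By Lemma~\ref{lem:Positivity}, $u$ has positive Taylor coefficients in $\xi$. Along the positive axis it increases analytically until it reaches the value $1$ at a finite point $\xi_*$. By Pringsheim's theorem, its series converges on the disc $|\xi|\le\xi_*$. At all points of this disc other than $\xi_*$ we have $|u|<1$, so the differential equation continues $u$ across them. The first singularities of the wave are therefore the $n$ points $\hat x$, modulo $2\pi$, at which $\xi=\xi_*$.

\begin{proof}[Proof of Proposition~\ref{pro:Flow}]
We must carry the convergence of~\eqref{eq:Comoving} up to these singularities and around them. To do so we solve the flow sideways.

Let $\ell=\int\rmd\psi/\kappa$ be the arc length measured from a fixed value of $z$, and write $\kappa=k(\ell,r)$. Put $W=-\ell_r-\kappa_\psi$, where $\ell_r$ is computed at fixed $\psi$. Equation~\eqref{eq:Flow} becomes
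\begin{equation}\label{eq:Sideways}
k_\ell=p,\qquad p_\ell=k_r-Wp-k^3+k,\qquad W_\ell=k^2-1.
\end{equation}
The wave gives a solution that does not depend on $r$. For this solution, $p=\rmi n\,ug(u)$ tends to $\rmi n(1-\epsilon)\ne0$ as $\xi$ increases to $\xi_*$. Hence $\ell$ and $W$ have finite limits. The polynomial ordinary differential equation continues the wave through the limit point, and there $k$ has a simple zero.

For the flow itself, the functions $(k,p,W)$ converge to this stationary solution for $\ell$ near $0$, uniformly for $r$ in compact subsets of $\Cset$. Suppose that the data of~\eqref{eq:Sideways} at $\ell=\ell_0$ are bounded by $B$ for $|r|<\rho+1$. By the Cauchy--Kovalevskaya theorem, the solution exists and is uniformly bounded for $|r|<\rho$ and $|\ell-\ell_0|<d$, where $d$ depends only on $B$. We apply this and Vitali's theorem finitely many times. It follows that, for large $\tau$, the function $k(\cdot,0)$ continues to any given relatively compact simply connected region of the Riemann surface of the wave, and converges there.

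By Lemma~\ref{lem:Decay}, $\kappa$ is close to $1$ on $|\Im\psi|\le c\tau$. With a suitable origin, $2\pi x$ is $C^1$-close to $\psi$ there, and $2\pi x-\rmi c\tau$ converges to $\hat x$. In particular $\log\kappa$ is holomorphic on $2\pi|\Im x|\le c\tau-1$.

Take a rectangle in the plane of $\hat x$ that is more than one period long, overlaps this strip, and reaches slightly above the singularities of the wave. Replace small neighborhoods of these singularities by discs in the variable $\ell$. The convergence holds on the resulting region. Away from the discs, $\log\kappa$ is therefore a holomorphic function of $x$. In each disc, $k$ has exactly one zero, which is simple, by Hurwitz's theorem. If $x^*$ is the value of $x$ at this zero, then $(x-x^*)^{3/5}$ is a coordinate on the disc, and it converges to the corresponding coordinate of the wave. So $\log\kappa$ is holomorphic on a slit disc of fixed radius around $x^*$.

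We obtain $n$ inflection points per period, and no other singularity up to a height above all of them. The lowest of them satisfy Definition~\ref{def:Inflectional}.
\end{proof}

\section{The passage near an inflection point}\label{sec:Passage}

From now on $Q$ is a fixed inflectional table, and we reuse the letters of the previous section. Let $x^*$ be one of its singular points, and measure $s$ from it. Then
\[
\chi(s,s')=\psi(0)+c\,(s^2+ss'+s'^2)+O(|s|^3+|s'|^3),\qquad c\ne0.
\]
In terms of the ratios $\rho=s_+/s$ and $\rho_+=s_{++}/s_+$, equation~\eqref{eq:Reflection} reads
\begin{equation}\label{eq:Ratios}
\rho_+^2+\rho_++\rho^{-1}+\rho^{-2}=4+O(s),
\end{equation}
with a holomorphic remainder. So $\rho_+$ is a holomorphic function of $(s,\rho)$ near $(0,1)$, equal to $1$ when $\rho=1$.

Put $z=(x-x^*)/y$. Since $1/z=\rho^{5/3}-1+O(s(\rho-1))$, we may use $(s,1/z)$ as coordinates, and $y_+/y=(z+1)/z_+$ is holomorphic in them. In view of~\eqref{eq:Lazutkin},
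\begin{equation}\label{eq:Blowup}
y_+=y\big(1+z^{-3}e(s,1/z)\big),\qquad z_+=\frac{z+1}{1+z^{-3}e(s,1/z)}=z+1+O(z^{-2}),
\end{equation}
where $e$ is holomorphic near $(0,0)$.

For $s=0$ we get a map $z\mapsto z_+$ that does not depend on the table. For large $|\Im z|$, its \emph{Fatou coordinates}
\[
\Phi^\pm=\lim_{n\to\pm\infty}(z_n-n)=z+O(1/|\Im z|)
\]
are defined. Its \emph{horn map} $h=\Phi^+\circ(\Phi^-)^{-1}$ commutes with the unit translation. So, in a lower half-plane,
\[
h(Z)=Z+\sum_{p\ge1}h_p\rme^{-2\pi\rmi pZ}.
\]

\begin{lemma}\label{lem:Horn}
$h_1\ne0$.
\end{lemma}

\begin{proof}
The map is real, so we may work in the upper half-plane. Let $\beta=(2\rho+1)/(\rho-1)$ and $\Jou(\beta)=\beta+1/\beta$. Then $z=(\beta-3)/5+O(1/\beta)$, and
\[
\rho^{-2}+\rho^{-1}-2=\frac{-9}{\Jou(\beta)+2},\qquad \rho_+^2+\rho_+-2=\frac{9}{\Jou(\beta_+-1)-2}.
\]
So the map~\eqref{eq:Ratios} with $s=0$ is
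\[
\varphi(\beta)=1+\Jou^{-1}\big(\Jou(\beta)+4\big)=\beta+5+O(\beta^{-2}),
\]
where $\Jou^{-1}$ takes values outside the open unit disc. The reflection $\iota(\beta)=1-\bar\beta$ conjugates $\varphi$ to its inverse.

Let $\mathcal H=\{\Im\beta\ge0,\ |\beta|\ge1,\ \Re\Jou(\beta)\ge-2\}$. The map $\varphi$ sends $\mathcal H$ into the quadrant $\{\Re\beta\ge2,\ \Im\beta\ge0\}$. On this quadrant it increases real parts by at least $4$. Hence $V=\Im\Phi^+=\lim\Im\varphi^n/5$ is continuous on $\mathcal H$, and harmonic and positive in its interior. It vanishes on the unit circle, where $\varphi$ is real. Moreover $V\circ\varphi=V$ and $\Im\Phi^-=V\circ\iota$.

Consider $U=V-V\circ\iota$ on $\Omega=\mathcal H\cap\{\Re\beta\le1/2\}$; note that $\iota(\Omega)\subset\mathcal H$. The boundary of $\Omega$ has three sides.
\begin{itemize}
\item On $\Re\beta=1/2$ we have $\iota(\beta)=\beta$, so $U=0$.
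\item On $\Re\Jou(\beta)=-2$ we have $\Jou(\beta)+4=\Jou(-\bar\beta)$. So $\iota(\beta)=\varphi(\beta)$ and $U=0$.
\item On the open arc of the unit circle, $U=-V\circ\iota<0$.
\end{itemize}
Since $U\to0$ at infinity, the maximum principle gives $U<0$ inside $\Omega$.

At infinity, $\Omega$ is asymptotic to the strip $-2<\Re\beta<1/2$, which has width $1/2$ in the coordinate $Z=\Phi^-$. There $U=\Im(h(Z)-Z)$. If $h_1$ were zero, $U$ would either vanish identically or be dominated by a harmonic of order at least two. In the second case it would change sign in this strip. Both cases are impossible.
\end{proof}

We return to the billiard. Fix a small $\delta>0$ and a large $R$. For large $q$, let $L=\lfloor\delta q\rfloor$. At distances of order $\delta$ from $x^*$ we use the coordinates $\big((X-x^*)/Y,\,Y\big)$ given by Lemma~\ref{lem:NormalForm}. In these coordinates, we define the \emph{passage map} $(Z,Y)\mapsto(\tilde Z,\tilde Y)$ by
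\[
f^{2L}(Z-L,Y)=(\tilde Z+L,\tilde Y).
\]

\begin{pro}\label{pro:Passage}
Let $\gamma=2\pi\rmi h_1/3\neq0$. For $|qY-1|\le1/20$, $|\Re Z|\le1$ and $-\delta q/2\le\Im Z\le-R-1$, we have, uniformly as $q\to\infty$,
\begin{align*}
\tilde Z-Z&=O\big(\rme^{2\pi\Im Z}+q^{-15}\big),\\
\tilde Y/Y-1&=(\gamma+o(1))\,\rme^{-2\pi\rmi Z}+O\big(\rme^{4\pi\Im Z}+q^{-15}\big).
\end{align*}
\end{pro}

\begin{proof}
We begin in the larger domain $|qY-1|\le1/10$, $|\Re Z|\le4$, $-\delta q-1\le\Im Z\le-R+1$. By~\eqref{eq:Blowup} and induction, the orbit satisfies
\[
z_n=Z+n+O(1/R),\qquad y_n=Y\big(1+O(1/R^2)\big),\qquad -L\le n\le L.
\]
So it stays near $x^*$ and avoids the slit. At both ends, $z$ differs from $(X-x^*)/Y$ by $O(1/q)$. Thus $\tilde Z-Z$ and $\tilde Y/Y-1$ are bounded holomorphic functions.

For bounded $Z$, the steps with $|n|\ge n_0$ contribute $O(1/n_0)$ to these functions, and $s\to0$ in the remaining steps. Hence $\tilde Z\to h(Z)$, and $\tilde Y/Y$ tends to a function $k(Z)$ independent of $qY$. At both ends the area form is $Y^2(1+o(1))\,\rmd Z\wedge\rmd Y$. So $k^3h'=1$, that is, $k=1+\gamma\rme^{-2\pi\rmi Z}+\cdots$.

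Let $g$ be either of the two bounded functions. Since $f^{2L}$ commutes with $f$, Lemma~\ref{lem:NormalForm} and Cauchy estimates give $g(Z+1,Y)-g(Z,Y)=O(q^{-17})$. Apply Cauchy's formula with the kernel $\pi\cot\pi(Z'-Z)$ on the rectangle $|\Re(Z'-Z)|\le1/2$, $-\delta q\le\Im Z'\le-R$. The vertical sides cancel up to $O(q^{-16})$. With the same error, the horizontal sides may be replaced by fixed unit segments. Expanding the kernel, we get
\[
g=g_0(Y)+g_1(Y)\rme^{-2\pi\rmi Z}+O\big(\rme^{4\pi\Im Z}+q^{-15}\big)
\]
in the domain of the statement. Here $g_1$ is a Fourier coefficient of $g$ on the line $\Im Z=-R$, so it converges to the corresponding coefficient of the limit.

When $\Im Z=-\delta q/2$, the whole orbit lies in a fixed compact subset of $\mathcal D$. Then $g=O(q^{-15})$ by Lemma~\ref{lem:NormalForm}. Therefore $g_0=O(q^{-15})$.
\end{proof}

\section{The return map at the resonance $1/q$}\label{sec:Return}

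We choose the origin of $x$ so that $0<x_1<\dots<x_m<1$. Let $F=f^q-(1,0)$ be the return map, written in the coordinates
\[
t=qX,\qquad I=q^2(Y-1/q).
\]
We set
\begin{gather*}
H=\sigma q-\frac{\log q}{2\pi},\qquad B_q=\gamma\sum_{j=1}^m\rme^{2\pi\rmi qx_j},\qquad \zeta(t)=\rme^{-2\pi(\rmi t+H)},\\
\nu(t)=\rme^{2\pi(|\Im t|-H)},\qquad \varepsilon(t)=\nu(t)+q^{-10}.
\end{gather*}

\begin{pro}\label{pro:Return}
Fix $K>0$. For large $q$, the map $F$ is holomorphic for $|\Re t|\le K$, $|I|\le K$, $|\Im t|\le H+K$, and it has the following properties.
\begin{enumerate}
\item $F(t,I)=(t+I,I)+O(\varepsilon)$.
\item If $\Im t\ge H-\log q$ and $I=O(\nu)$, the increment of $I$ equals $(B_q+o(1))\zeta(t)+O(\nu^2)$.
\item Along any sequence of $q$ for which all the $\rme^{2\pi\rmi qx_j}$ converge, $F$ converges in the coordinates $(t-\rmi H,I)$, locally uniformly on $\Cset^2$, to a holomorphic automorphism $M$ of $\Cset^2$.
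\end{enumerate}
\end{pro}

\begin{proof}
By reality we may assume that $\Im t\ge0$. Describe the $n$-th point of the orbit by
\[
X_n=t_n/q+nY_n,\qquad Y_n=1/q+I_n/q^2,
\]
so that $F(t,I)=(t_q+I_q,I_q)$. The steps taken in a fixed compact subset of $\mathcal D$ change $(t_n,I_n)$ by $O(q^{-15})$ in total. When the orbit comes close to $x_j^*$, we apply Proposition~\ref{pro:Passage}. Modulo integers, the variable $Z$ equals
\begin{equation}\label{eq:Phase}
\frac{t_n-qx_j^*}{1+I_n/q}
\end{equation}
at the entrance, and $\tilde Z$ is the same expression at the exit. Since $\Im Z=\Im t-\sigma q+O(1)$, the passage changes $I_n$, and hence $t_n$, by $O(\varepsilon)$. There are at most $m$ passages, so (1) follows.

If $\Im t\ge H-\log q$, then~\eqref{eq:Phase} equals $t_n+x_jI_n-qx_j^*+o(1)$. So the passage adds
\[
\big(\gamma\rme^{2\pi\rmi qx_j}+o(1)\big)\,\zeta(t_n+x_jI_n)
\]
to $I_n$, and it preserves $t_n+x_jI_n$ up to $o(1)$. This proves (2). In the limit each passage is an entire shear, which adds to $I$ a function of the preserved quantity $t+x_jI$. This proves (3).
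\end{proof}

Take $K=20$ and a large constant $K_0$. For $|\Re t|\le15$ and $|\Im t|\le H-K_0$, we can replace $I$ by the coordinate $J=t\circ F-t=I+O(\varepsilon)$. For $|J|\le1$, the map becomes
\begin{equation}\label{eq:Return}
t_+=t+J,\qquad J_+=J+G(t)+\mathcal R(t,J),
\end{equation}
with $G=O(\varepsilon)$ and $\mathcal R=O(\varepsilon J)$. Its Jacobian at $J=0$ is $1+\mathcal R_J-G'$. This equals $1+O(G)$, because the invariant density has bounded logarithmic derivatives. Hence
\begin{equation}\label{eq:Remainder}
\mathcal R=O\big(|J|(|G|+|G'|)+\varepsilon|J|^2\big).
\end{equation}

Near the real axis, the error $q^{-10}$ is much larger than $\nu$. The next lemma removes it from $G$.

\begin{lemma}\label{lem:G}
For $|\Re t|\le10$ and $|\Im t|\le H-K_0$, we have, uniformly as $q\to\infty$,
\[
G(t)=B_q\zeta(t)+\bar B_q\zeta(-t)+o(1)\,\nu(t)+O(\nu(t)^2).
\]
\end{lemma}

\begin{proof}
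Put $H_1=H-\frac12\log q$ and $H_2=H-\log q$. For $|\Im t|\ge H_2$, the claim is part (2) of Proposition~\ref{pro:Return}.

In our coordinates, $f(t,J)=(t+1+J/q,J)+O(\varepsilon)$. Write $f(t,0)=(t',J')$ and compare the two sides of $F\circ f=f\circ F$ at $(t,0)$. The first component gives $J'=O(G(t))$. The second then gives
\begin{equation}\label{eq:Quasiperiodic}
G(t')=G(t)(1+O(\varepsilon)),\qquad t'=t+1+O(\varepsilon).
\end{equation}
Let $N$ be the maximum of $|G|/\nu$ for $|\Re t|\le12$ and $|\Im t|\le H_1+1$. There $\varepsilon=O(q^{-\pi})$. By~\eqref{eq:Quasiperiodic} and a Cauchy estimate,
\begin{equation}\label{eq:Difference}
|G(t+1)-G(t)|\le Cq^{-\pi}N\nu(t),\qquad -11\le\Re t\le10,\quad|\Im t|\le H_1.
\end{equation}

Let $|\Re t|\le1/2$ and $|\Im t|\le H_2$. Take a rectangle of width one, bounded by $|\Im w|=H_1$, that contains $0$ and $t$ at distance at least $1/4$ from its sides. Integrate
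\[
G(w)\,\frac{\sin^3\pi t}{\sin^3\pi w}\,\frac{\pi\,\rmd w}{\sin\pi(w-t)}
\]
along its boundary. The residue at $t$ is $G(t)$. The residue at $0$ is $-P(t)$, where $P=c_0+c_1\zeta(t)+\bar c_1\zeta(-t)$ for some constants $c_0,c_1$. The kernel has period one, so by~\eqref{eq:Difference} the vertical sides contribute $O(q^{1-\pi}N\nu(t))$. The horizontal sides contribute $O(\rme^{-2\pi(H_1-H_2)}N\nu(t))=O(q^{-\pi}N\nu(t))$. Using~\eqref{eq:Difference} again, we obtain
\begin{equation}\label{eq:GP}
G=P+o(1)N\nu,\qquad|\Re t|\le11,\quad|\Im t|\le H_2.
\end{equation}

Next we estimate $c_0$. Let $\alpha=A(X,Y)\rmd X$, with $A(X,0)=0$, be a primitive of the area form. Then $f^*\alpha-\alpha=\rmd S$ for some function $S$ near the boundary. Put $S_q=\sum_{i<q}S\circ f^i$. On the real curve $J=0$, the form $\rmd S_q$ is a nonzero constant times $G(t)(1+o(1))\rmd t$.

By Birkhoff's theorem~\cite{Bi}, there is a $(1,q)$-periodic orbit. Any such orbit has a step $y\le1/q$, so Lemma~\ref{lem:NormalForm} gives $I=O(q^{-10})$ along it. Its points near $X=0$ thus lie on our curve $J=0$, at distances $1+o(1)$ from one another. Since $S_q$ takes the same value at all of them, \eqref{eq:GP} gives $c_0=o(1)N\rme^{-2\pi H}$.

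On the line $\Im t=H_2$ we now find that $c_1=B_q+o(1)(1+N)$. So $|G|\le(C+o(1)N)\nu$ for $|\Re t|\le11$, and then for $|\Re t|\le12$ by~\eqref{eq:Quasiperiodic}. Hence $N=O(1)$, and~\eqref{eq:GP} proves the lemma.
\end{proof}

\section{Splitting of the separatrices}\label{sec:Splitting}

The numbers $\rme^{2\pi\rmi x_j}$ are distinct, so their Vandermonde matrix is invertible. Since $\gamma\ne0$, there is $c_*>0$ such that any $m$ consecutive integers contain a $q$ with
\begin{equation}\label{eq:Good}
|B_q|\ge c_*.
\end{equation}
We only consider large integers $q$ with this property.

By Lemma~\ref{lem:G}, the real zeros of $G$ are simple, and there are two in each period. The trace of the differential of $F$ at such a zero is $2+G'$. So there are exactly two $(1,q)$-periodic orbits, one elliptic and one hyperbolic.

Let $t_1$ and $t_2=t_1+1+O(q^{-10})$ be consecutive hyperbolic points, with $|t_1|\le1$. Put $\theta=2\pi(t-t_1)/(t_2-t_1)$, rescale $J$ by the same factor, and set $\lambda^2=4\pi|B_q|\rme^{-2\pi H}$. We compare $F$ with the pendulum, whose separatrix and energy are
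\[
\theta_0(\tau)=4\arctan\rme^\tau,\qquad J_0(\tau)=2\lambda\sech\tau,\qquad E=\tfrac12J^2+\lambda^2(\cos\theta-1).
\]
For a large constant $R$, let $D$ be the complement in $\Cset$ of the closed sectors
\[
\big|\arg\big(\tau-\pi\rmi(k+\tfrac12)+R\lambda\big)\big|\le\pi/4,\qquad k\in\Zset.
\]
Write $a=|\sech\tau|$. On $D$ and on $-D$ we have $\lambda a\le C/R$ and $|\Re\theta_0|\le4\pi$. Since $\sin(\theta_0/2)=\sech\tau$, the weight $\nu$ is comparable to $\lambda^2(1+a^2)$. So the curve $(\theta_0,J_0)$ stays in the domain of Lemma~\ref{lem:G} when $R$ is large. We denote by $\eta$ positive quantities that tend to zero as $q\to\infty$.

\begin{lemma}\label{lem:Graphs}
There is a holomorphic function $J^u=J_0(1+O(\eta+\lambda a))$ on $D$, real on the real axis, with the following property. The point $(\theta_0(\tau),J^u(\tau))$ is the image under $F$ of the point of the same curve with parameter
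\[
\tau_-=\tau-\lambda\big(1+O(\eta+\lambda a)\big).
\]
The same holds for $F^{-1}$, with a function $J^s$ on $-D$ and a step of the opposite sign. The real parts of these curves are initial arcs of the upper unstable branch of $(0,0)$ and of the upper stable branch of $(2\pi,0)$.
\end{lemma}

\begin{proof}
Let $\theta=\theta_0(\tau)$, with $\tau\in\pm D$, and let $|J|\le3\lambda a$. Both $G$ and $\sin\theta$ vanish at $\theta=0$ and $\theta=2\pi$. So Lemma~\ref{lem:G}, the Schwarz lemma at these two points, and~\eqref{eq:Remainder} give
\[
\theta_+=\theta+J,\qquad J_+=J+\lambda^2\sin\theta+O\big((\eta+\lambda a)\lambda^2a(1+a)\big).
\]
We have $|\sin\theta|\le2a(1+a)$ and $|\cos\theta|\le1+2a^2$. Taylor's formula then yields
\[
|E_+-E|\le e(\tau):=C(\eta+\lambda a)\lambda^3a^2(1+a),
\]
where $C$ does not depend on $R$.

Consider sequences with $\tau_0=\tau\in D$ and $|\tau_{k+1}-\tau_k+\lambda|\le\lambda/10$. They remain in $D$. Along any of them,
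\[
\sum_{k\ge1}\lambda\,a(\tau_k)^p\big(1+a(\tau_k)\big)\le C\,a(\tau)^p,\qquad p=2,3.
\]
Indeed, $a$ is comparable to $\rme^{\Re\tau}$ for $\Re\tau\le-1$. In the rest of $D$ it is comparable to the inverse of the distance to the nearest pole. Moreover, the shape of $D$ gives $|\tau_k-\tau_*|\ge C^{-1}(|\tau-\tau_*|+k\lambda)$ for every pole $\tau_*$.

Let $b(\tau)$ be the supremum of $\sum_{k\ge1}e(\tau_k)$ over these sequences. Then
\[
b\le C(\eta+\lambda a)\lambda^2a^2,\qquad b(\tau_1)+e(\tau_1)\le b(\tau).
\]
The holomorphic functions $E$ on $D$ that are real on the real axis and satisfy $|E|\le b$ form a compact convex set. Each of them defines a curve
\[
\theta=\theta_0(\tau),\qquad J=J_0\sqrt{1+2E/J_0^2}=J_0\big(1+O(\eta+\lambda a)\big).
\]
On this curve, $\theta_+=\theta_0(\tau_+)$ with $\tau_+=\tau+\lambda(1+O(\eta+\lambda a))$. Take $R$ and then $q$ large. By Rouch\'e's theorem, each $\tau\in D$ comes from exactly one $\tau_-$ in the disc $|\tau_--\tau+\lambda|<\lambda/10$. The energy of the image point is a new holomorphic function of $\tau$, bounded by $b(\tau_-)+e(\tau_-)\le b(\tau)$.

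This defines a continuous self-map of our set, and the Schauder--Tychonoff theorem gives a fixed point. It is the desired curve. Backward orbits on it converge to $(0,0)$, which identifies its real part. The inverse map satisfies the same estimates, so the stable curve is obtained in the same way.
\end{proof}

\begin{pro}\label{pro:Splitting}
For all large $q$ satisfying~\textup{(\ref{eq:Good})}, the functions $J^u$ and $J^s$ do not agree on any real interval.
\end{pro}

\begin{proof}
Suppose that they do, for a sequence of $q$ tending to infinity. Then they agree on the square $|\Re\tau|+|\Im\tau|<\pi/2-R\lambda$. Put $\tau=\pi\rmi/2+\lambda w$. For bounded $w$ we have $\rme^{-\rmi\theta_0}=(4+o(1))/(\lambda w)^2$.

Pass to a subsequence, using Montel's theorem and part (3) of Proposition~\ref{pro:Return}. In the coordinates $(t-\rmi H,I)$, the unstable curves converge to a holomorphic curve $\Gamma^u(w)$ defined for $|\arg(w+R)|>\pi/4$. Its first component is
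\begin{equation}\label{eq:Log}
\frac{1}{\pi\rmi}\log w+\text{constant}.
\end{equation}
It satisfies $M^{-1}(\Gamma^u(w))=\Gamma^u(g(w))$, with $g(w)=w-1+O(1/w)$. The stable curves converge to a similar curve $\Gamma^s$, defined on the opposite sector. The two limits agree on the quadrant $\Im w+|\Re w|<-R$.

We now parameterize these curves by time. On the sector $|\arg(w+R')|>\pi/3$, with $R'$ large, we have $g'=1+O(w^{-2})$. So, for a fixed $w_0$, the limit $n(w)=\lim_k(g^k(w)-g^k(w_0))$ exists. It satisfies $n\circ g=n-1$ and $n'=1+O(1/w)$. Hence it is injective, and $n(w)=w+O(\log|w|)$. By Rouch\'e's theorem, its image contains all large $n$ with $|\arg n|\ge2\pi/5$.

Since $M$ is entire, iteration extends $\Gamma^u$ to an entire curve $W^u:\Cset\to\Cset^2$ with $M(W^u(n))=W^u(n+1)$. It is injective, because $M$ and~\eqref{eq:Log} are. Its first component is $O(\log|n|)$ for large $n$ with $|\arg n|\ge2\pi/5$. Likewise we get an injective entire curve $W^s$, whose first component is $O(\log|n|)$ for large $n$ with $|\arg n|\le3\pi/5$.

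The analytic set $\{(n,n'):W^u(n)=W^s(n')\}$ has an irreducible component of dimension one, which comes from the common quadrant. Both projections are injective on it. So it is the graph of an injective holomorphic function $\phi$ on a domain $\mathcal U\subset\Cset$. This graph is closed in $\Cset^2$, so $\phi\to\infty$ at every finite boundary point of $\mathcal U$.

Near such a point, extend $1/\phi$ by zero outside $\mathcal U$. The extension is continuous, and it is holomorphic where it does not vanish. By Rad\'o's theorem it is holomorphic. Thus $\phi$ is an injective meromorphic function on $\Cset$, that is, a M\"obius map. On the common quadrant $\phi(n+1)=\phi(n)+1$, so $\phi$ is a translation.

Therefore $W^u(n)=W^s(n+c)$ for some $c$ and all $n$. The first component of $W^u$ is then an entire function that is $O(\log|n|)$ in all directions. By Liouville's theorem it is constant, which contradicts~\eqref{eq:Log}.
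\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Criterion}]
The claims about periodic orbits and separatrices have been proved. By Lazutkin's theorem~\cite{La1}, every neighborhood of the boundary contains an annulus bounded by two smooth invariant circles whose rotation numbers enclose $1/q$, for some $q$ as in Proposition~\ref{pro:Splitting}. Suppose that $f$ has zero entropy on this annulus.

Angenent~\cite{An} proved that an area-preserving twist map of a closed annulus with zero topological entropy has an essential invariant circle for every rotation number between those of the boundary circles. By Birkhoff's theorem, these circles are uniformly Lipschitz graphs. Let their rotation numbers decrease to $1/q$. In the limit we get an invariant Lipschitz graph of rotation number $1/q$, on which $F$ moves no point backward.

This graph contains a $(1,q)$-periodic orbit. It cannot contain the elliptic one, because an elliptic matrix preserves no nonempty set of rays inside an open half-plane. So its arc between two consecutive hyperbolic points is both the upper unstable branch of the first and the upper stable branch of the second. This contradicts Proposition~\ref{pro:Splitting}, and so the entropy is positive.

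By Katok's theorem~\cite{Ka}, a smooth surface diffeomorphism with positive entropy has transverse homoclinic orbits. By Cushman's theorem~\cite{Cu}, an analytic area-preserving map with such an orbit has no nonconstant analytic first integral.
\end{proof}

Theorem~\ref{thm:Main} follows from Proposition~\ref{pro:Flow} and Theorem~\ref{thm:Criterion}. Note that a resonant caustic of rotation number $1/q$ would give a continuum of $(1,q)$-periodic orbits.

For ancient solutions, that is, those defined for all $t<T$, no restriction on the time is needed.

\begin{pro}
Let $Q_t$, $-\infty<t<T$, be a closed convex solution of the curvature flow that is not a shrinking circle. Then the conclusions of Theorem~\ref{thm:Main} hold at every time.
\end{pro}

\begin{proof}
Daskalopoulos, Hamilton and \v{S}e\v{s}um~\cite{DHS} proved that $Q_t$ is an Angenent oval. After a rotation, $\kappa^2$ is thus proportional to $A-\cos2\psi$, for some $A=A(t)>1$. The Lazutkin parameter is a multiple of $\int(A-\cos2\psi)^{-1/6}\rmd\psi$.

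By the Schwarz--Christoffel formula, it maps the half-strip $0<\Re\psi<\pi/2$, $\Im\psi>0$ onto a convex quadrilateral. This quadrilateral has two right angles on the real axis. It has the angle $5\pi/6$ at the zero of $\kappa$, and the angle $\pi/6$ at the image of $\rmi\infty$, which lies higher. At the zero $\psi_*$ of $\kappa$, both $\kappa$ and $s-s(\psi_*)$ are holomorphic functions of $\sqrt{\psi-\psi_*}$ with a simple zero. Reflecting in the vertical sides, we see that $Q_t$ is inflectional with two singular points. So Theorem~\ref{thm:Criterion} applies.
\end{proof}

\end{document}
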